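\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The Sylvester bound for anti-canonical volumes]{The Sylvester bound for anti-canonical volumes of Fano varieties, uniformly in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

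\begin{abstract}
Zou determined the largest anti-canonical volume of a $d$-dimensional $\frac1q$-lc toric Fano variety. We remove the toric hypothesis, in all dimensions at once, for every $q$ above an explicit absolute constant. The bound also holds for real $q$ in this range. For $d\geq3$ it is attained only when $q$ is an integer and the variety is Zou's weighted projective space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Upper bounds for anti-canonical volumes}
We work over $\bC$. A \emph{weak Fano} variety is a projective klt variety $X$ with $-K_X$ nef and big. By Birkar's theorem \cite{Bir21}, the volume $\Vol(-K_X)$ of an $\epsilon$-lc weak Fano variety is bounded in terms of $\epsilon$ and $d=\dim X$. We are interested in the best bound.

The surface case is due to Jiang \cite{Jia13}. Jiang and Zou \cite{JZ24} found the correct order $\epsilon^{-4}$ for threefolds. Recently Bie, Du and Yu \cite{BDY26} proved the bound $C_d\,\epsilon^{-(2^d-d-1)}$ in every dimension. Its exponent is optimal by Ambro's examples \cite{Amb16}, while the constant $C_d$ comes from \cite{Bir21} and is not explicit.

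For a real number $q\geq1$, put
\[
u_{1,q}=q,\qquad u_{i+1,q}=u_{i,q}(u_{i,q}+1),\qquad V_d(q)=\frac{2u_{d,q}^2}{q^{d+1}}.
\]
For integers $q\geq1$ and $d\geq3$, Zou \cite[Theorem~1.1]{Zou24} proved that $V_d(q)$ is the largest volume of a $\frac1q$-lc \emph{toric} Fano variety of dimension $d$. The case $q=1$ goes back to \cite{AKN15,BKN22}. Throughout the paper we set
\[
q_0=2^{10^7}.
\]

\begin{thm}\label{main}
Let $d\geq1$ be an integer and $q\geq q_0$ a real number. Every $d$-dimensional $\frac1q$-lc weak Fano variety $X$ satisfies
\[
\Vol(-K_X)\leq\frac{2u_{d,q}^2}{q^{d+1}}.
\]
For $d\geq3$, equality holds exactly when $q$ is an integer and the anti-canonical model of $X$ is
\begin{equation}\label{wps}
\bP\Big(\frac{2u_{d,q}}{1+u_{1,q}},\dots,\frac{2u_{d,q}}{1+u_{d-1,q}},1,1\Big).
\end{equation}
\end{thm}

The threshold $q_0$ does not depend on $d$. Thus for one fixed integer $q\geq q_0$ the theorem gives the exact maximum, and the unique Fano variety attaining it, in every dimension. The proof does not use \cite{Bir21}. We have not optimized $q_0$, and the method does not decide whether the bound holds for small values such as $q=2$.

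\begin{cor}\label{pairs}
Let $q\geq q_0$ be real. Let $M_d(q)$ be the supremum of $\Vol(-K_X)$ over all $d$-dimensional projective $\frac1q$-lc pairs $(X,\Delta)$, where $\Delta\geq0$ is a $\bQ$-divisor and $-(K_X+\Delta)$ is nef and big. For $d\geq3$ we have
\[
V_d(\lfloor q\rfloor)\leq M_d(q)\leq V_d(q).
\]
In particular, $M_d(q)/q^{2^d-d-1}\to2$ as $q\to\infty$.
\end{cor}

\subsection{Reduction to lower dimension}
The proof of Theorem~\ref{main} is an induction which starts from the following alternative.

\begin{thm}\label{reduction}
Let $d\geq2$ and $q\geq q_0$, and let $X$ be a $d$-dimensional $\frac1q$-lc weak Fano variety with $\Vol(-K_X)>2^{-2^d}V_d(q)$. Then there are a number $a\in[\frac1q,2^{-20}]$ and a $\frac1{q^2(1+a)}$-lc weak Fano variety $X'$ of dimension $d-1$ such that
\[
\Vol(-K_X)\leq\frac{(1+a)^d}{a^{d-1}}\Vol(-K_{X'}).
\]
\end{thm}

For $a=\frac1q$ this is exactly the recursion satisfied by $V_d$. For $a>\frac1q$ the parameter $q^2(1+a)$ is larger than $u_{2,q}$, and the induction raises this error to a power of order $2^d$. So a direct iteration works only when $q$ is exponentially large in $d$. To remove the dependence on $d$, we prove an inequality for two consecutive steps (Proposition~\ref{two}). It plays the role of the Product-Sum inequalities of \cite{Ave12} and \cite[Theorem~3.1]{Zou24}, with an error term which measures the failure of the situation to be toric.

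\subsection{Lower bounds for log discrepancies over a base}
The proof of Theorem~\ref{reduction} needs an effective estimate in the direction of Shokurov's conjecture on fibrations, which was proved in \cite{Bir23}. The notation $A[w]$ and the width $\wid$ are explained in Section~2.

\begin{thm}\label{fibre}
Let $f:Y\to Z$ be a projective contraction of smooth varieties whose very general fibre $G$ has dimension $r\geq1$. Let $(Y,B)$ be a log smooth sub-$\epsilon$-lc sub-pair, $0<\epsilon\leq1$, such that $-(K_Y+B)$ is semiample and big over $Z$ and $h^0(G,\lceil-B\rceil|_G)=1$. Let $D\geq6r^2$ be an integer and $H$ a divisor on $Y$ such that
\[
H|_G\geq\lceil-B\rceil|_G,\qquad \wid(H|_G)\leq D-1,
\]
and the linear system of $H|_G$ defines a generically finite map. Then every integral valuation $w$ of $\bC(Z)$ satisfies
\[
A_{Y,B}[w]\geq D^{-8r^5}\epsilon^{r+1}.
\]
\end{thm}

Two features matter here: $r+1<2^r$ for $r\geq2$, and in our application the logarithm of the constant has polynomial growth in $r$.

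Induction on the base through the canonical bundle formula is also the strategy of \cite{BDY26}, where Mori fibre spaces are used and the relative exponent is $2^r$. That paper, building on work of Jiao, likewise computes discrepancies from the roots of polynomials over valued fields. In place of Mori fibre spaces we use rational fibrations built from Seshadri curves, following ideas of \cite{EKL95,HK03,Nak05,AI20}. Bounding multiplicities by slopes of the tangent sheaf is an idea of Ran and Clemens \cite{RC00}.

\subsection{Organization of this paper}
Section~2 fixes notation and states the results that we quote. Section~3 constructs a rational fibration on any weak Fano variety, together with a weak Fano model of its base. Section~4 proves Theorem~\ref{fibre} and the sharper inequalities for one and two steps of relative dimension one. Section~5 compares the volume of a variety with that of its base. Section~6 proves the remaining statements above.

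\section{Preliminaries}

\subsection{Valuations}
A \emph{valuation} of a function field means $v=\lambda\ord_F$, where $F$ is a prime divisor on some model and $\lambda\in\bQ_{>0}$. It is \emph{integral} if $\lambda\in\ZZ$. The log discrepancy $A_{Y,B}(v)$ with respect to a sub-pair is homogeneous in $\lambda$. Thus $(Y,B)$ is sub-$\epsilon$-lc if $A_{Y,B}(v)\geq\epsilon$ for all integral $v$.

For a rational top form $\Omega$, put $A_\Omega(v)=\lambda(1+\ord_F\Omega)$. Both functions are unchanged by (crepant) pull-back to a finite extension of the field. If $K_Y=\dv\Omega$ and the functions $g_i$ generate $\OO_Y(-m(K_Y+B))$ at the centre of $v$, for a sufficiently divisible $m$, then
\begin{equation}\label{Aformula}
A_{Y,B}(v)=A_\Omega(v)-\tfrac1m\min\nolimits_i v(g_i).
\end{equation}
For a dominant map $Y\dashrightarrow Z$ and a valuation $w$ of $\bC(Z)$, put
\[
A_{Y,B}[w]=\min\{A_{Y,B}(v): v|_{\bC(Z)}=w\}.
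\]
Our sub-pairs are sub-klt over the generic point of $Z$, so the minimum is attained on a log resolution.

Let $w$ be a valuation of $k=\bC(Z)$, extended to $\bar k$. For $c\in\bar k$ and $s\in\bQ$ define
\[
[c,s]_w\Big(\sum p_i(x-c)^i\Big)=\min_i\,(w(p_i)+is).
\]
Every valuation of $k(x)$ over $w$ is the restriction of some $[c,s]_w$ (see \cite[1.4.4]{Ber90}). For a top form $\omega$ on $Z$ we have $A_{dx\wedge\omega}([c,s]_w)=A_\omega(w)+s$. If $w$ is integral, $c\in k$ and $s\in\ZZ$, then $[c,s]_w$ is integral on $k(x)$.

We use Minkowski's theorem in this form: if $n$ real linear forms on a lattice of rank $n$ have determinant of absolute value less than $\epsilon^n$, then they all have absolute value less than $\epsilon$ at some nonzero lattice point.

\subsection{Widths}
Let $M$ be a $\bQ$-effective $\bQ$-divisor on a smooth projective variety $G$ of dimension $r$. Its \emph{width} is
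\[
\wid(M)=\sup\{\mult_x\Theta:0\leq\Theta\sim_\bQ M\},\qquad x\in G\text{ very general}.
\]
It is unchanged by birational pull-back. Counting jets gives
\[
h^0(\lfloor M\rfloor)\leq(\lfloor\wid(M)\rfloor+1)^r,\qquad \Vol(M)\leq\wid(M)^r.
\]
Let $k\subset\bC$ be a countable algebraically closed field. The \emph{$k$-closure} of a point is the smallest subvariety defined over $k$ that contains it. The point is called \emph{$k$-generic} in that subvariety.

\begin{lem}[{\cite{EKL95}}]\label{EKL}
Suppose that $G$ and $M$ are defined over $k$ and that $M$ is nef. Let $C$ be an irreducible curve through a $k$-generic point $x$ of $G$, and let $0\leq\Theta\sim_\bQ M$. Then $\mult_C\Theta\geq\mult_x\Theta-M\cdot C/\mult_xC$.
\end{lem}

\begin{proof}
Spread $(x,C,\Theta)$ out to a family over $k$. The marked points dominate $G$. By \cite[Lemma~2.1, Proposition~2.3]{EKL95}, for a general member there is $0\leq\Theta'\sim_\bQ M$ which does not contain $C$ and has $\mult_x\Theta'\geq\mult_x\Theta-\mult_C\Theta$. Intersect $\Theta'$ with $C$.
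\end{proof}

\subsection{Positivity}
A real curve class is \emph{movable} if it is nonnegative on effective divisors. Harder--Narasimhan filtrations exist for such classes, and maximal slopes are additive under reflexive tensor products \cite{GKP16}. Besides the minimal model program \cite{BCHM10} and standard facts from \cite{Laz04}, we use the following four results.

\begin{thm}\label{quoted}\leavevmode
\begin{enumerate}
\item \cite[Theorem~1.4]{Ou} Let $X$ be projective, $\bQ$-factorial and lc, with $-K_X$ nef. Then every torsion-free quotient of $T_X$ has nonnegative degree on every movable class.
\item \cite[Theorem~1.4]{CP19} Let $Z$ be smooth and projective. A term $\mathcal F$ of the Harder--Narasimhan filtration of $T_Z$ for a movable class, with $\mu_{\min}(\mathcal F)>0$, is an algebraically integrable foliation.
\item \cite[Theorem~1.1]{Fuj} Let $(Y,\Delta)$ be a projective lc pair with $k(K_Y+\Delta)$ Cartier, and let $f$ map $Y$ onto a smooth projective variety $Z$. Then $f_*\OO_Y(k(K_{Y/Z}+\Delta))$ is weakly positive.
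\item \cite[Theorem~2.7]{Amb04} Let $f:Y\to Z$ be a contraction of smooth projective varieties. Let $(Y,\Delta)$ be sub-klt over the generic point, with $K_Y+\Delta\sim_\bQ f^*P$. Suppose that $h^0(\lceil-\Delta\rceil)=1$ on the general fibre of a crepant log resolution. On each model of $Z$ put $B_Z=\sum_\Gamma(1-A_{Y,\Delta}[\ord_\Gamma])\Gamma$. Then on all sufficiently high models $P\sim_\bQ K_Z+B_Z+M_Z$, where $M_Z$ is nef and both $M_Z$ and $K_Z+B_Z$ are compatible with pull-back.
\end{enumerate}
\end{thm}

\subsection{The functions $V_d$}
Put $F_d(a)=(1+a)^d/a^{d-1}$. For $d\geq2$ this function decreases on $(0,1]$. We have $V_1=2$ and
\begin{gather}
V_d(q)=F_d(1/q)\,V_{d-1}(u_{2,q}),\label{rec}\\
q^{2^d-d-1}\leq V_d(q)\leq2^{2^d+1}q^{2^d-d-1},\label{size}\\
2^{d-3}\leq\frac{\partial\log V_d}{\partial\log q}\leq2^d\qquad(d\geq2,\ q\geq4).\label{deriv}
\end{gather}
Here \eqref{size} follows from $q^{2^{d-1}}\leq u_{d,q}<(q+1)^{2^{d-1}}$. For \eqref{deriv}, the derivative equals $2^d\prod_{i<d}\big(1-\frac1{2(1+u_{i,q})}\big)-d-1$. Now use $d+1\leq\frac34\cdot2^d$ and the identity
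\begin{equation}\label{sum}
\sum_{i<d}\frac1{1+u_{i,q}}+\frac1{u_{d,q}}=\frac1q.
\end{equation}

\section{Quotients of weak Fano varieties}

In this section $X$ is a $\bQ$-factorial weak Fano variety of dimension $d\geq2$, and $\sigma>0$ is the Seshadri constant of $-K_X$ at a very general point. Set
\[
\eta=2^{-20},\qquad\Lambda_r=2^{21r}(r!)^3,\qquad D_r=(r+2)\Lambda_r.
\]

A \emph{quotient} of $X$ is a dominant map $X\dashrightarrow Z$ whose general fibre is irreducible of dimension $r\geq1$. We allow $Z$ to be a point, and put $n=\dim Z=d-r$. By flattening, we can choose $Z$ smooth, projective and as high as we wish, and a log resolution $\pi:Y\to X$ with a morphism $f:Y\to Z$, such that every divisor mapped by $f$ into codimension at least two is $\pi$-exceptional.

Let $E$ be the reduced $\pi$-exceptional divisor, and write
\[
L=\pi^*(-K_X)=-(K_Y+B),\qquad \Xi=K_Y+E+L=E-B.
\]
The coefficients of $\Xi$ are the log discrepancies of the components of $E$. Let $G$ be a very general fibre of $f$, and put $W=\wid(L|_G)$.

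\begin{definition}
A quotient is \emph{good} if $W\leq\Lambda_r\sigma$ and $\pi_*(f^*K_Z+\frac\eta WL)$ is pseudo-effective.
\end{definition}

These conditions do not depend on the choice of $Y$ and $Z$.

\begin{lem}\label{chain}
There is a quotient with $W\leq2r\sigma$.
\end{lem}

\begin{proof}
Let $X$ be defined over a countable algebraically closed field $k_0$. Let $x\in X$ be $k_0$-generic and put $k_1=\overline{k_0(x)}$. Call an irreducible curve $C$ \emph{short at} $y\in C$ if $-K_X\cdot C\leq2\sigma\mult_yC$.

Start with $x_0=x$ and $U_0=\{x\}$. If some curve $C_{i+1}$ short at $x_i$ is not contained in $U_i$, choose a very general point $x_{i+1}\in C_{i+1}$ and let $U_{i+1}$ be its $k_1$-closure. Then $U_{i+1}$ contains $C_{i+1}$, so it strictly contains $U_i$. The process stops at a variety $U=U_\ell$ of dimension $r\geq\ell\geq1$. By conjugation, $U$ contains every curve that is short at a $k_1$-generic point of $U$.

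Let $g\in\operatorname{Aut}(\bC/k_0)$ send $x$ to a $k_1$-generic point of $U$. We claim that $g(U)=U$. After composing $g$ with an automorphism fixing $g(k_1)$, we may assume that each $g(x_i)$ is generic in $g(U_i)$ over the compositum of $k_1$ and $g(k_1)$. The $k_1$-closure of $g(x_i)$ then contains $g(U_i)\ni g(x)$, hence contains $U$. Since $g(C_{i+1})$ is short at $g(x_i)$, induction shows that all $g(x_i)$ are $k_1$-generic points of $U$. So $g(U)\subset U$, which proves the claim.

If $h$ fixes $k_0(x)$, the claim applies to both $g$ and $gh$, and gives $h(U)=U$. So the Chow point of $U$ is $\varphi(x)$ for a rational map $\varphi$ defined over $k_0$. By the claim, $\varphi$ is constant on $U$. Also every $k_0$-generic point $x'$ lies on the cycle $\varphi(x')$. Hence $\varphi$ is a quotient with fibre $U$.

All $x_i$ are generic in $U$ over $\overline{k_0(\varphi(x))}$. Suppose that $0\leq\Theta\sim_\bQ L|_G$ has multiplicity greater than $2r\sigma$ at $x$. We may take $\Theta$ defined over $k_1$. Lemma~\ref{EKL} on $G$ gives $\mult_{x_{i+1}}\Theta\geq\mult_{x_i}\Theta-2\sigma$. So $\Theta$ contains the $k_1$-generic point $x_\ell$ of $G$, which is impossible.
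\end{proof}

\begin{prop}\label{exist}
Good quotients exist.
\end{prop}

\begin{proof}
By Lemma~\ref{chain} there are quotients with $W\leq\Lambda_r\sigma$. Choose one with $r$ maximal, and suppose that it is not good. By duality on $X$, there is a movable class $\gamma$ on $Y$ which vanishes on the components of $E$ and satisfies
\[
L\cdot\gamma=1,\qquad\kappa:=-f^*K_Z\cdot\gamma>\eta/W.
\]
We take slopes with respect to $\gamma$ and $f_*\gamma$. In computing degrees on $Y$ we may ignore $E$, and hence the preimage of any subset of codimension two in $Z$.

Let $\beta_1\geq\dots\geq\beta_n$ be the Harder--Narasimhan slopes of $T_Z$, with multiplicities. Their sum is $\kappa$, so there is a largest $j$ with $\beta_j>\frac\kappa{j(j+1)}$. Then $j=n$ or $\beta_j>\beta_{j+1}$. By Theorem~\ref{quoted}(2), the term $\mathcal F$ of rank $j$ defines a map $Z\dashrightarrow Z'$. Let $G'$ be the very general fibre of the quotient $X\dashrightarrow Z'$. It has dimension $r'=r+j$, and we may assume that it is smooth and fibred over a leaf of $\mathcal F$ with fibre $G$. We shall bound $W'=\wid(L|_{G'})$.

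First, for sufficiently divisible $m$ we have
\begin{equation}\label{mumax}
\mu_{\max}(f_*\OO_Y(mL))\leq m(1+W\kappa).
\end{equation}
Indeed, by Theorem~\ref{quoted}(1), subsheaves of $\Omega_Y$ have degree at most $0$. The kernel of $\Omega_Y\to T_{Y/Z}^*$ has degree at least $-\kappa$, so subsheaves of $T_{Y/Z}^*$ have slope at most $\kappa$. Given $\mathcal W\subset f_*\OO_Y(mL)$, filter $f^*\mathcal W$ by the kernels of the maps to jets along the fibres. In codimension one outside $E$, the $i$-th graded piece embeds in $\Sym^iT^*_{Y/Z}\otimes\OO_Y(mL)$, and it is zero for $i>mW$. This proves \eqref{mumax}.

Next filter $H^0(Y,mL)\otimes\OO_Z$ by the kernels of the maps to jets of $f_*\OO_Y(mL)$ along $\mathcal F$. In codimension one, the $i$-th graded piece embeds in $\Sym^i\mathcal F^*\otimes f_*\OO_Y(mL)$. Let $\rho_i$ be its rank. These pieces make up a quotient of a trivial sheaf, so their total degree is nonnegative. Hence
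\begin{equation}\label{average}
\frac{\sum i\rho_i}{m\sum\rho_i}\leq\frac{1+W\kappa}{\beta_j}\leq\frac{2j(j+1)W}\eta.
\end{equation}
The $\rho_i$ are the dimensions of the graded pieces of the image of $H^0(Y,mL)$ in $H^0(G',mL)$, filtered by the order along $G$. This image has codimension $o(m^{r'})$, because $L$ is semiample and big and $G'$ is general. So the left side of \eqref{average} tends to
\[
\frac1{\Vol(L|_{G'})}\int_0^T\Vol(L|_{G'}-t\ord_G)\,dt,
\]
where $T=\sup\{\mult_G\Theta:0\leq\Theta\sim_\bQ L|_{G'}\}$. By concavity of $\Vol^{1/r'}$, this limit is at least $T/(r'+1)$.

Finally, the normal bundle of $G$ in $G'$ is trivial. So the leading term along $G$ of a section of $mL|_{G'}$ is a tuple of sections of $mL|_G$, and therefore $W'\leq W+T$. As $j\leq r'-1$, we obtain $W'\leq2r'^3W/\eta\leq\Lambda_{r'}\sigma$. This contradicts the maximality of $r$.
\end{proof}

\begin{lem}\label{good}
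A good quotient has the following properties.
\begin{enumerate}
\item $\wid((\Xi+\lambda L)|_G)\leq\lambda W+\eta$ for all rational $\lambda\geq0$.
\item $h^0(G,\lceil-B\rceil|_G)=1$.
\item $W\leq D_r$, and there is a divisor $H$ as in Theorem~\ref{fibre} with $D=D_r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $c>\eta/W$ be rational. There are an ample $\bQ$-divisor $P$ on $Z$ and a $\pi$-exceptional divisor $E_1\geq0$ with $f^*(K_Z-P)+cL+E_1\sim_\bQ\Theta\geq0$. As $G$ is very general, $\Theta$ does not contain it.

Apply Theorem~\ref{quoted}(3), with $\Delta$ the sum of $E$ and a general effective divisor $\bQ$-linearly equivalent to $(1+\lambda)L$. It shows that for divisible $k$ and $s\in H^0(G,k(\Xi+\lambda L))$, some power $s^l$ extends to a section of
\[
lk\big(\Xi+\lambda L-f^*K_Z+f^*P\big)+E_2,
\]
where $E_2\geq0$ is $\pi$-exceptional. Multiply by the equation of $lk\Theta$. The divisor of the product is a member of $|lk(\lambda+c)L|$ plus a $\pi$-exceptional divisor. So $\mult_xs\leq k(\lambda+c)W$ at a very general $x\in G$. Now let $c\to\eta/W$.

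(2) We have $0\leq\lceil-B\rceil\leq\Xi$ and $\wid(\Xi|_G)<1$.

(3) Put $\ell=\lfloor(r+1)/\sigma\rfloor+1$ and $H_1=K_Y+\lceil-\ell(K_Y+B)\rceil$. The Seshadri constant of $\ell L|_G$ at a very general point exceeds $r+1$. By Kawamata--Viehweg vanishing, $H_1|_G$ separates $1$-jets there. By (2) this forces $\ell>1$. Hence $\sigma\leq r+1$ and $W\leq D_r$.

Choose $H\sim H_1+\lceil-B\rceil$ with $H|_G\geq\lceil-B\rceil|_G$. Since $H_1\leq\Xi+(\ell-1)L$, part (1) gives
\[
\wid(H|_G)\leq(\ell-1)W+2\eta\leq(r+1)\Lambda_r+2\eta\leq D_r-1.\qedhere
\]
\end{proof}

By Lemma~\ref{good}(2), the condition on $h^0$ in Theorem~\ref{quoted}(4) holds for $\Delta=B+\Theta$ whenever $\Theta|_G\geq0$ and $(G,\Delta|_G)$ is sub-klt.

\begin{prop}\label{base}
For a good quotient with $n\geq1$, there is a $\bQ$-factorial weak Fano variety $X'$ birational to $Z$ with the following properties.
\begin{enumerate}
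\item Every prime divisor on $X'$ is dominated by a prime divisor on $X$.
\item $A_{X'}(w)\geq A_X[w]$ for every valuation $w$ of $\bC(Z)$.
\item Let $0<\alpha\leq1$. If $(G,B|_G+\alpha\Theta)$ is sub-lc for all $0\leq\Theta\sim_\bQ L|_G$, then
\[
\Vol(-K_X)\leq\Big(\frac{r+1}\alpha\Big)^n\Vol(L|_G)\Vol(-K_{X'}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $E_Z$ be the sum of the prime divisors on $Z$ that are not dominated by a prime divisor on $X$. Then $f^*E_Z$ is supported in $E$, so $E_Z$ has Iitaka dimension $0$. If a divisor $\Delta$ on $Y$ is effective outside $E$, then the associated divisor $B_Z$ is effective outside $E_Z$.

Since $L$ is semiample and big, there are an ample $\bQ$-divisor $P$ on $Z$ and $0\leq\Theta\sim_\bQ L-f^*P$ with $(Y,B+\Theta)$ sub-klt. By Theorem~\ref{quoted}(4), on a high model we have $K_Z+B_Z+M_Z+P\sim_\bQ0$, with $(Z,B_Z)$ sub-klt and $M_Z+P$ nef and big. After passing to a higher model, we get a sub-klt divisor $\Delta_Z\sim_\bQ-K_Z$ such that $\Delta_Z-B_Z$ is effective and big, and the supports of $\Delta_Z$ and $E_Z$ together have simple normal crossings.

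Choose $N\geq0$ with support $E_Z$ such that the coefficients of $\Delta_Z+N$ along $E_Z$ lie in $(0,1)$. Then $(Z,\Delta_Z+N)$ is klt with big boundary, and $K_Z+\Delta_Z+N\sim_\bQ N$. By \cite{BCHM10} it has a good minimal model. This model contracts $N$, so it is of Fano type. Running the MMP for its anti-canonical divisor gives $X'$, and (1) holds.

(2) Given $w$, take a general $0\leq\Theta\sim_\bQ L$. By Bertini's theorem, $A_{Y,B+\Theta}[w]=A_X[w]$. On a high model $p:Z\to X'$, Theorem~\ref{quoted}(4) gives
\[
0\sim_\bQ K_Z+B_Z+M_Z=p^*(K_{X'}+p_*B_Z+p_*M_Z).
\]
Here $p_*B_Z\geq0$ by (1), and $p^*p_*M_Z\geq M_Z$ by the negativity lemma. So $K_Z+B_Z\geq p^*K_{X'}$, which proves (2).

(3) Let $L'=p^*(-K_{X'})$. Let $C\subset Z$ be a very general curve cut out by members of a multiple of $L'$, and let $Y_C=f^{-1}(C)$. The curve $C$ avoids the $p$-exceptional divisors, including $E_Z$. So $K_Z\cdot C=-L'\cdot C$, and every fibre of $Y_C\to C$ has a component not contained in $E$.

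Take positive rational numbers $\alpha'<\alpha$ and $t<\frac{L^{r+1}\cdot Y_C}{(r+1)L^r\cdot G}$. By Siu's criterion \cite[Theorem~2.2.15]{Laz04}, there is $0\leq\Theta\sim_\bQ L|_{Y_C}-tG$. Apply Theorem~\ref{quoted}(4) to $B|_{Y_C}+\alpha'\Theta+\Theta'$, with $\Theta'\sim_\bQ(1-\alpha')L|_{Y_C}$ general. We obtain
\[
L'\cdot C-\alpha't=\deg B_C+\deg M_C\geq0.
\]
So the numbers $m_i=L^{r+i}\cdot(f^*L')^{n-i}$ satisfy $m_1/m_0\leq(r+1)/\alpha$. They form a log-concave sequence, hence $m_n\leq m_0(m_1/m_0)^n$. This is (3).
\end{proof}

\begin{lem}\label{curve}
Suppose that a good quotient has $r=1$. Then $G\simeq\bP^1$, the set $E\cap G$ has one or two points, and $\deg\Xi|_G\leq\eta$.
\end{lem}

\begin{proof}
By Lemma~\ref{good}(1), $2g(G)-2+|E\cap G|+W=\deg\Xi|_G\leq\eta$. So it is enough to exclude $E\cap G=\emptyset$. In that case $G\simeq\bP^1$ and $W=2$. Since the quotient is good, there is $\Theta\sim_\bQ L+4f^*K_Z$ that is effective outside $E$. Apply Theorem~\ref{quoted}(4) to $B+\frac13\Theta+\Theta'$, with $\Theta'\sim_\bQ\frac23L$ general. It gives $\frac13K_Z\sim_\bQ B_Z+M_Z$. Pushing forward shows that $K_{X'}$ is pseudo-effective, which is absurd.
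\end{proof}

\begin{definition}
For each $X$ we fix a good quotient and, if $n\geq1$, a variety $X'$ as in Proposition~\ref{base}, which we call the \emph{base} of $X$. We say that $X$ has \emph{type I} if $r=1$ and $E\cap G$ is a single point. Its \emph{parameter} is then $a=\deg\Xi|_G\leq\eta$. Otherwise $X$ has \emph{type II}.
\end{definition}

The parameter is the log discrepancy of a prime divisor over $X$. So it is rational, and $a\geq\epsilon$ if $X$ is $\epsilon$-lc.

\section{Inequalities for log discrepancies}

\subsection{Arbitrary relative dimension}

\begin{proof}[Proof of Theorem~\ref{fibre}]
We may assume that $w$ has value group $\ZZ$. Let $\OO\subset k=\bC(Z)$ be its valuation ring, $\varpi$ a uniformizer and $\kappa$ the residue field. We work with log smooth models over $\OO$, with $B$ transformed crepantly. They are localizations of varieties, so Kawamata--Viehweg vanishing applies. Let $U_j\subset\bC(Y)$ be the space of sections of $jH$ on the original generic fibre. The space $U_1$ contains $1$ and $r$ functions algebraically independent over $k$. Hence
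\[
\binom{j+r}r\leq\dim_kU_j\leq(jD)^r.
\]
Put $l=D^{2r^2}$ and $J=l^{r-1}$.

\emph{Step 1. There are a valuation $v$ computing $A_{Y,B}[w]$ and algebraically independent $t_1,\dots,t_r\in U_J$ such that $v$ is monomial on $k(t_1,\dots,t_r)$.}

By Kodaira's lemma and tie-breaking, on a suitable model there is a divisor $B'$ with simple normal crossing support and the following properties:
\begin{itemize}
\item $B'\geq B$ on the generic fibre, and $-(K_Y+B')$ is ample over $\OO$;
\item one component $S$ of the special fibre has coefficient $1$ in $B'$, and all other coefficients are less than $1$;
\item $v=\frac1N\ord_S$ computes $A_{Y,B}[w]$, where $N=\ord_S\varpi$.
\end{itemize}
Change base to $\OO'=\OO[\varpi^{1/N}]$, with fraction field $k'$. Then resolve and pull $B'$ back crepantly, keeping the notation. Now the part $S$ of coefficient $1$ is a disjoint union of components of multiplicity one, corresponding to the extensions of $v$. The divisor $-(K_Y+B')$ is nef and big both over $\OO'$ and on $S$. Put $B_S=(B'-S)|_S$.

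Let $M$ be a $\bQ$-divisor that is nef over $\OO'$, contains no component of $S$, and has simple normal crossings with $B'$. By vanishing,
\begin{equation}\label{lift}
H^0(Y,\lceil M-B'\rceil+S)\longrightarrow H^0(S,\lceil M|_S-B_S\rceil)\quad\text{is onto}.
\end{equation}
For $M=0$ the source has rank one over $\OO'$, and the target contains $H^0(S,\OO_S)$. So $S$ is geometrically connected, and $v$ has a unique extension, again denoted by $v$.

The set $\{g\in U_j\otimes k':v(g)\geq0\}$ is an $\OO'$-lattice, because $S$ still defines a valuation after completing $\OO'$. Its reduction $\bar U_j\subset\kappa(S)$ therefore has dimension $\dim U_j$. Let $p(j)$ be the transcendence degree of $\kappa(\bar U_j)$ over $\kappa$. It is nondecreasing in $j$, and $p(1)\geq1$.

We claim that $p(lj)=p(j)=p<r$ is impossible. Suppose that it holds. After blowing up, the two lattices generate free divisors $M_j,M_{lj}\geq0$ not containing $S$. Over $\bar\kappa$, let $g:S\to T$ be the contraction defined by $(M_j+M_{lj})|_S$. Then $\dim T=p$, and there are nef and big $\bQ$-divisors $P,P'$ on $T$ with $M_j|_S\sim g^*P$ and $\frac1lM_{lj}|_S\sim_\bQ g^*P'$.

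Apply \eqref{lift} to $M=\frac1lM_{lj}+(p-1)M_j$. The source lies in the lattice of $U_{rj}\otimes k'$, since $H\geq\lceil-B\rceil$ on the generic fibre. So the effective divisor $\Theta=\lceil M|_S-B_S\rceil$ has $h^0(\Theta)\leq(rjD)^r$.

Cut $S$ successively by $p-1$ general members of $|g^*P|$. The result is fibred over a curve. Restrict further to $\lfloor P'\cdot P^{p-1}\rfloor$ general fibres. By vanishing, all these restriction maps are surjective on sections of $\Theta$. Each of the fibres carries a nonzero section, so
\[
P'\cdot P^{p-1}\leq2(rjD)^r.
\]
On the other hand, the degree of a nondegenerate projective variety exceeds its codimension. Hence $P^p\geq\dim\bar U_j-p\geq j^r/r!$, and likewise $P'^p\geq l^{-p}(lj)^r/r!\geq lj^r/r!$. The Hodge inequality $(P'\cdot P^{p-1})^p\geq P'^p(P^p)^{p-1}$ now gives
\[
l\leq(2\,r!\,r^rD^r)^p\leq D^{2rp}<l.
\]
This proves the claim, and so $p(J)=r$.

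The lattice in $U_J\otimes k'$ is Galois stable. It is therefore generated by elements $\varpi^{i/N}t$ with $t\in U_J$. Choose $r$ of these with algebraically independent residues. This completes Step~1.

\emph{Step 2. A Lipschitz estimate.}
Put $R=3(2JD)^r\leq D^{2r^4}$. The degree of $\bC(Y)$ over $k(t)=k(t_1,\dots,t_r)$ is at most $\Vol(JH|_G)\leq R$. For $\theta\in\bQ^r$ let $\nu_\theta$ be the monomial valuation of $k(t)$ over $w$ with $\nu_\theta(t_i)=\theta_i$. Let $h(\theta)$ be the minimum of $A_{Y,B}$ on the extensions of $\nu_\theta$. We claim that
\begin{equation}\label{lip}
|h(\theta)-h(\theta')|\leq2R\,\|\theta-\theta'\|_\infty.
\end{equation}

Take $\Omega=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}\wedge\omega$ with $A_\omega(w)=0$. Then $A_\Omega$ vanishes on all these extensions. In \eqref{Aformula}, choose generators over $\OO$ and let $g$ be a general $\bC$-linear combination of them. Then $-mh(\theta)$ is the largest value of $g$ under an extension of $\nu_\theta$, and the same holds for $\theta'$. Let $\Phi=\sum\Phi_i(t)g^i=0$ be the irreducible polynomial relation over $k$. Its Newton polygon gives
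\[
-mh(\theta)=\max_{i\geq1}\frac{\nu_\theta(\Phi_0)-\nu_\theta(\Phi_i)}i.
\]
So \eqref{lip} follows once we know that $\deg_t\Phi\leq mR$.

On the generic fibre, $\Omega$ has only simple poles, along zeros and poles of the $t_i$, and $-B\leq H$. So the polar divisor of $g$ is bounded by a member of $|m(r+2)JH|$. Let $M_t$ and $M_g$ be the free divisors defining the maps $t$ and $g$ to $\bP^r$ and $\bP^1$. Then
\[
\deg_t\Phi\leq M_t^{r-1}\cdot M_g\leq\frac{m(r+2)}r\Big(M_t+\frac{M_g}{m(r+2)}\Big)^r\leq3m(2JD)^r=mR.
\]

\emph{Step 3. Approximation.}
By Step~1, $A_{Y,B}[w]=h(\theta)$ for some $\theta$. Put $T=\lceil4R^2/\epsilon\rceil\leq5R^2/\epsilon$. Dirichlet's theorem gives an integer $1\leq i\leq T^r$ and $z\in\ZZ^r$ with $\|i\theta-z\|_\infty\leq1/T$. The valuation $i\nu_{z/i}$ is integral, and its extensions have ramification index at most $R$. Therefore
\[
\epsilon\leq R\,i\,h(z/i)\leq RT^rh(\theta)+2R^2/T\leq RT^rh(\theta)+\epsilon/2.
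\]
Since $2R(5R^2)^r\leq D^{8r^5}$, the theorem follows.
\end{proof}

In the rest of Section~4 and in Section~5, $X$ is as in Section~3 and is $\epsilon$-lc, where $\epsilon=1/q$ and $q\geq q_0$. Put $C_r=D_r^{8r^5}$.

\begin{cor}\label{general}
If $n\geq1$, then $X'$ is $\epsilon^{r+1}/C_r$-lc, and Proposition~\ref{base}(3) applies with $\alpha=\epsilon^r/C_r$.
\end{cor}

\begin{proof}
The first assertion follows from Lemma~\ref{good}, Theorem~\ref{fibre} and Proposition~\ref{base}(2).

For the second, let $0\leq\Theta\sim_\bQ L|_G$ and let $\beta\in[\epsilon,1]$ be rational. Let $t$ be the coordinate on $\mathbb A^1$. Let $A_0$ be the log discrepancy on $G\times\mathbb A^1$ with respect to $B|_G\times\mathbb A^1+G\times\{0\}$. It is at least $\epsilon$ on every prime divisor other than $G\times\{0\}$, on any model. Resolve the ideal $\OO(-m\Theta)+(t^{m\beta})$ for a divisible $m$. On the resolution there is a sub-pair with log discrepancy
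\[
A_0(v)+\beta v(t)-\min\{v(\Theta),\beta v(t)\}.
\]
It is sub-$\epsilon$-lc, and its general fibre is $(G,B|_G)$. The $m$-th multiple of its anti-log-canonical divisor is generated over $\mathbb A^1$ by the equation of $m\Theta$ and by $t^{m\beta}H^0(G,mL)$. So Theorem~\ref{fibre} applies.

Let $v_0$ be a valuation on $G$ with $v_0(\Theta)>0$. Extend $\beta v_0/v_0(\Theta)$ monomially by $v(t)=1$. The theorem gives $\beta A_{G,B|_G}(v_0)/v_0(\Theta)\geq\epsilon^{r+1}/C_r$. Let $\beta\to\epsilon$.
\end{proof}

\subsection{Relative dimension one}
Suppose that $r=1$ and put $k=\bC(Z)$. In type I, write $\bC(X)=k(x)$ with $E\cap G=\{\infty\}$. Fix a top form $\omega$ on $Z$, take $K_X=\dv(dx\wedge\omega)$, and let $m$ be sufficiently divisible.

By \eqref{Aformula} on the generic fibre, the sections $P$ of $-mK_X$ are polynomials in $k[x]$ of degree at most $e=m(1+a)$. Two general sections have degree $e$ and no common root. Moreover,
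\begin{equation}\label{line}
A_X([c,s]_w)=A_\omega(w)+\max_P\Big(s-\tfrac1m[c,s]_w(P)\Big).
\end{equation}
The term for $P$ is piecewise linear in $s$. Its left slope is $1-i/m$, where $i$ is the number of roots of $P$ in the disc $\{z\in\bar k:w(z-c)\geq s\}$. In particular, the slopes of \eqref{line} lie in $[-a,1]$.

We shall also use the following consequence of the homogeneity of the resultant. If $P,P'$ have degree $e$ and both have value at least $h$ under $[c,s]_w$, then
\begin{equation}\label{res}
w(\operatorname{Res}(P,P'))\geq2eh-e^2s.
\end{equation}

For the optimal discrepancy bound in relative dimension one without the parameter $a$, see \cite{Che22}.

\begin{lem}\label{one}
Let $X$ have type I with parameter $a$, and put $Q=q^2(1+a)$.
\begin{enumerate}
\item For every valuation $v$ over $w$, there are $c\in k$ and $s$ in the value group of $v$ with $A_X([c,s]_w)\leq A_X(v)$.
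\item $A_X[w]\geq1/Q$ for all integral $w$. Hence $X'$ is $\frac1Q$-lc.
\item For each prime divisor $\Gamma$ on $X'$ there are $c_\Gamma\in k$ and $s_\Gamma\in\ZZ$, almost all zero, with $A_X([c_\Gamma,s_\Gamma]_{\ord_\Gamma})\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $v=[c',s']_w$. The values $v(x-c)$ for $c\in k$ are discrete and at most $s'$. Let $s=v(x-c)$ be the largest. Then $[c,s]_w=[c',s]_w$.

For $s<\rho\leq s'$, the disc $\{w(z-c')\geq\rho\}$ contains no point of $k$. So it contains no point of the henselization $k^h$, in which $k$ is dense. It is therefore not stable under $\operatorname{Gal}(\bar k/k^h)$, for otherwise it would contain the mean of the conjugates of $c'$. Since it has a disjoint conjugate, it contains at most $e/2\leq m$ roots of each $P$. So $A_X([c',\rho]_w)$ is nondecreasing for $\rho\in[s,s']$.

(2) By (1), $\mu=A_X[w]$ is attained at some $[c,s_0]_w$ with $c\in k$. For integers $i\geq1$ and $j$, the valuation $i[c,j/i]_w$ is integral. Hence
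\[
\max\{i\mu+(j-is_0),\ i\mu-a(j-is_0)\}\geq\epsilon.
\]
These two linear forms in $(i,j)$ have determinant $\pm\mu(1+a)$. Their absolute values cannot both be less than $\epsilon$ at a nonzero integer point: the case $i=0$ is clear, and otherwise we may take $i>0$. Minkowski's theorem gives $\mu(1+a)\geq\epsilon^2$.

(3) By Proposition~\ref{base}(1), there is a valuation $v=\frac1h\ord_F$ over $\ord_\Gamma$, where $F$ is a prime divisor on $X$ and $h\geq1$ is an integer. Apply (1) to $v$. If $h=1$, then $s\in\ZZ$. If $h\geq2$, replace $s$ by $\lfloor s\rfloor$; the log discrepancy is then at most $\frac12+a$. For almost all $\Gamma$, \eqref{line} gives $A_X([0,0]_{\ord_\Gamma})=1$.
\end{proof}

\begin{lem}\label{twopoints}
If $r=1$ and $E\cap G$ has two points, then $X'$ is $\frac1{12\eta q^2}$-lc.
\end{lem}

\begin{proof}
Let $w$ be integral and $\mu=A_X[w]$. After an extension of $k$ of degree at most two, the points are $x=0$ and $x=\infty$, and $2w$ is still integral. Let $a_0,a_\infty$ be their coefficients in $\Xi$. Formula \eqref{line} still holds. Each $P$ is now $x^{m(1-a_0)}$ times a polynomial of degree at most $m(a_0+a_\infty)\leq m\eta$.

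So a disc not containing $0$ contains at most $m$ roots, and $\mu$ is attained at some $[0,s_0]_w$. The slopes of $s\mapsto A_X([0,s]_w)$ lie in $[-\eta,\eta]$. Put $T=\lceil2\eta q\rceil\leq3\eta q$, and choose integers $1\leq i\leq T$ and $j$ with $|2is_0-j|\leq1/T$. The integral valuation $2i[0,\frac j{2i}]_w$ gives $\epsilon\leq2T\mu+\eta/T\leq2T\mu+\epsilon/2$. Now apply Proposition~\ref{base}(2).
\end{proof}

\subsection{Two consecutive steps}
Let $d\geq3$. Suppose that $X$ has type I with parameter $a$, and that its base $X'$ has type I with parameter $b$ and base $X''$. Put $Q=q^2(1+a)$, so that $1/Q\leq b\leq\eta$.

\begin{prop}\label{two}
Let $w$ be a valuation of $k=\bC(X'')$ with value group $\ZZ$, and put $\mu=A_{X'}[w]$. Then
\begin{equation}\label{twoineq}
\epsilon^3\leq\mu\,(1+b)\,\frac{(1+a+2\theta a)^2}a
\end{equation}
holds with $\theta=2$. It holds with $\theta=18\xi$ if $0\leq\xi\leq\frac1{10}$ and
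\begin{equation}\label{near}
b\leq\frac{1+\xi}Q,\qquad\mu\leq\frac{1+\xi}{Q(Q+1)}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1. Coordinates.}
Write $\bC(X')=k(z)$, where $z=\infty$ has log discrepancy $b$ on $X'$, and the closed points of $\mathbb A^1_k$ are prime divisors on $X'$. By Lemma~\ref{one}(1) for $X'$, after translating $z$ the value $\mu$ is attained at $[0,\tau_0]_w$. For $\tau\in\bQ$ put
\[
w_\tau=[0,\tau_0+\tau]_w,\qquad\tau^-=\min\{\tau,0\},\qquad\bar A(\tau)=\mu+\max\{\tau,-b\tau\}.
\]
Take $\omega=dz\wedge\omega''$ with $A_{\omega''}(w)=0$.

By the Chinese remainder theorem in $k[z]$, an affine change of $x$ over $k(z)$ makes $c_\Gamma=s_\Gamma=0$ in Lemma~\ref{one}(3) for all closed points $\Gamma\in\mathbb A^1_k$. Then all sections $P$ lie in $k[z,x]$. By Proposition~\ref{base}(2) and Lemma~\ref{one}(1), there are valuations $v_0=[c_0,s_0]_{w_0}$ and $v_\infty=[c_\infty,-\rho]_{\ord_\infty}$, with $c_0,c_\infty\in k(z)$, such that $A_X(v_0)\leq\mu$ and $A_X(v_\infty)\leq b$. By \eqref{line} this means
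\begin{equation}\label{values}
v_0(P)\geq m(\tau_0+s_0-\mu),\qquad v_\infty(P)\geq-m(1+b+\rho).
\end{equation}
The leading coefficient of a general $P$, and the resultant of two general sections, are nonzero elements of $k[z]$. Their orders at $\infty$ are at most $0$. By \eqref{values} and \eqref{res}, this gives $a\rho\leq1+b$ and $\rho\geq-2(1+b)/(1-a)\geq-3$.

We assume for now that $\rho\geq6$. Then $a^*=(1+b)/\rho$ lies in $[a,\frac15]$.

\emph{Step 2. A vector bundle of rank two.}
Let $\varpi$ be a uniformizer of $w$. For a sufficiently divisible $N$, put $\OO_1=\OO_w[\varpi^{1/N}]$ and $\zeta^N=z\varpi^{-\tau_0}$. Let $\Sigma=\bP^1_{\OO_1}$, with coordinate $\zeta$. Its function field $F$ is Galois over $k(z)$, and each $w_\tau$ extends uniquely to $F$.

For each prime divisor of $\Sigma$ we choose a lattice in $F\oplus Fx$. At the special fibre we take the basis $1,(x-c_0)\varpi^{-s_0}$. At $\zeta=\infty$ we take $1,(x-c_\infty)\zeta^{-N\rho}$. Elsewhere we take $1,x$. These lattices define a Galois stable reflexive sheaf $\mathcal E$ with a global section $1$. Since $\Sigma$ is a regular surface, $\mathcal E$ is locally free.

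Regard $P$ as an element of $\Sym^e(F\oplus Fx)$. Near the point $\zeta=0$ of the special fibre, \eqref{values} gives
\[
P\in\varpi^{m(\tau_0+s_0-\mu)}\Sym^e\mathcal E,\qquad\det\mathcal E=\varpi^{-s_0}(1\wedge x)\,\OO_\Sigma,
\]
because both statements can be checked in codimension one. Near the point $\zeta=\infty$ of the special fibre the same holds, with extra factors $\zeta^{Nm(1+b+\rho)}$ and $\zeta^{-N\rho}$ respectively.

Let $p(\tau)\geq0$ be the order of the section $1$ of $\mathcal E$ under $w_\tau$. For $\tau\geq0$, it is the minimum of the values of two fixed elements of the local ring at the first point. For $\tau\leq0$ the same holds at the second point. So on each half-line $p$ is concave and nondecreasing in $|\tau|$. Hence
\begin{equation}\label{concave}
p(\tau)\leq p(\tau_1)(1+\tau/\tau_1)\qquad\text{if }\tau_1\neq0,\ \tau/\tau_1\geq0.
\end{equation}

Over the valuation ring of $w_\tau$, the bundle $\mathcal E$ has a basis $1/\gamma$, $(x-c)/\gamma'$ with
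\[
w_\tau(\gamma)=p(\tau),\qquad w_\tau(\gamma\gamma')=s_0+\rho\tau^-.
\]
Replacing $c$ by the mean of its conjugates, we may take $c\in k(z)$. For $s\in\bQ$ put $v_{\tau,s}=[c,s_0+s]_{w_\tau}$ and $s'=s-\rho\tau^-$. The two basis elements have values $-p(\tau)$ and $s'+p(\tau)$ under $v_{\tau,s}$. Therefore
\[
\tfrac1mv_{\tau,s}(P)\geq\tau_0+s_0-\mu+(1+b+\rho)\tau^-+(1+a)\min\{-p(\tau),s'+p(\tau)\}.
\]
As $A_\omega(w_\tau)=\tau_0+\tau$, formula \eqref{line} yields
\begin{equation}\label{key}
A_X(v_{\tau,s})\leq\bar A(\tau)+\max\{s'+(1+a)p(\tau),\ -as'-(1+a)p(\tau)\}.
\end{equation}
Taking $s'=-2p(\tau)$ gives $A_X[w_\tau]\leq\bar A(\tau)-(1-a)p(\tau)$. Thus
\begin{equation}\label{deficit}
0\leq(1+a)p(\tau)\leq2\big(\bar A(\tau)-A_X[w_\tau]\big).
\end{equation}

\emph{Step 3. The error term.}
We claim that
\begin{equation}\label{error}
(1+a)p(\tau)\leq
\begin{cases}
\theta(\mu/b+\tau)&\text{if }\tau\geq0,\\
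\theta(\mu-b\tau)&\text{if }\tau\leq0.
\end{cases}
\end{equation}
For $\theta=2$ this follows from \eqref{deficit} and $A_X\geq0$.

Now assume \eqref{near}. Choose $\delta\in[0,1)$ with $\tau_0+\delta\in\ZZ$. The valuations $w_\delta$ and $iw_{\delta-1/i}$, for $i\geq1$, are integral. By Lemma~\ref{one}(2),
\begin{equation}\label{tests}
A_X[w_\delta]\geq\frac1Q,\qquad A_X[w_{\delta-1/i}]\geq\frac1{iQ}.
\end{equation}
By \eqref{deficit} the same lower bounds hold for $\bar A$. The first one gives
\[
\delta\geq\frac1Q-\mu\geq\frac{Q-\xi}{Q(Q+1)}\geq\frac{0.9}Q,\qquad\text{and so}\qquad\mu-b\delta\leq\mu-\frac\delta Q\leq\frac\xi{Q^2}.
\]
For $i\delta\leq1$ we have $i\bar A(\delta-1/i)=b+i(\mu-b\delta)$. Taking $i=\lfloor1/\delta\rfloor\geq\frac1{2\delta}$ gives $b\delta-\mu\leq2\delta\xi/Q\leq2\xi b\delta$. Hence
\[
\frac\mu b\geq(1-2\xi)\delta\geq\frac1{2Q},\qquad\delta\leq\frac\mu{(1-2\xi)b}\leq\frac{1+4\xi}{Q+1}.
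\]

It follows that $\bar A(\delta)\leq(1+4\xi)/Q$. By \eqref{deficit} and \eqref{tests}, $(1+a)p(\delta)\leq8\xi/Q$. So for $\tau\geq0$, \eqref{concave} gives
\[
(1+a)p(\tau)\leq\frac{8\xi}Q(1+2Q\tau)\leq16\xi\Big(\frac\mu b+\tau\Big).
\]

Next take $i=\lfloor Q/2\rfloor$ and $\tau_1=\delta-1/i\leq-\frac1{2Q}$. Then
\[
i\bar A(\tau_1)-\frac1Q\leq\frac\xi Q+\frac{i\xi}{Q^2}\leq\frac{3\xi}{2Q},
\]
so $(1+a)p(\tau_1)\leq9\xi/Q^2$. For $\tau\leq0$ we obtain
\[
(1+a)p(\tau)\leq\frac{9\xi}{Q^2}(1+2Q|\tau|)\leq18\xi(\mu+b|\tau|).
\]
This proves \eqref{error}.

\emph{Step 4. Minkowski's theorem.}
Consider the linear forms in $(i,\tau,s)$
\begin{align*}
\ell_0&=(1+\theta/b)\mu\,i+(1+\theta)\tau+s,\\
\ell_1&=(1+\theta)\mu\,i-\big((1+\theta)b+\rho\big)\tau+s,\\
\ell_2&=\mu\,i+\tau-a^*s.
\end{align*}
We have $-as'\leq\max\{s',-a^*s'\}$, and $\bar A(\tau)-a^*s'=\ell_2(1,\tau,s)$ for both signs of $\tau$. So \eqref{key} and \eqref{error} give $A_X(v_{\tau,s})\leq\max_j\ell_j(1,\tau,s)$.

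The points for which $i$, $i\tau_0+\tau$ and $is_0+s$ are integers form a lattice of covolume one. At such a point with $i>0$, the valuation $iv_{\tau/i,s/i}$ is integral, so $\max_j\ell_j\geq\epsilon$. At a lattice point with $i=0$, the inequalities $|\ell_0|,|\ell_1|<\epsilon$ force $\tau=s=0$. By Minkowski's theorem,
\begin{align*}
\epsilon^3\leq|\det(\ell_0,\ell_1,\ell_2)|
&=\mu\big(1+(1+\theta)a^*\big)\Big(\frac{(1+b)(1+a^*)}{a^*}+2\theta\Big)\\
&\leq\mu(1+b)\frac{(1+a^*+2\theta a^*)^2}{a^*}.
\end{align*}
Since $\theta\leq2$, the last expression decreases in $a^*$ on $(0,\frac15]$. This proves \eqref{twoineq} when $\rho\geq6$.

Finally, suppose that $\rho<6$. Replace $\rho$ by $6$ and $b$ by $b+9a$. Then \eqref{values} remains true, because the slopes of \eqref{line} are at least $-a$. The argument with $\theta=2$ applies unchanged to these new numbers, and the last display gives $\epsilon^3\leq24\mu$. This is stronger than \eqref{twoineq}.
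\end{proof}

For $X$ of type I, put
\[
y=\log(aq)\geq0,\qquad\lambda=\log\frac Q{u_{2,q}}=\log\frac{1+a}{1+\epsilon}.
\]
Then
\begin{equation}\label{lambda}
0\leq\lambda\leq a-\epsilon\leq\eta\min\{y,1\}.
\end{equation}

\begin{cor}\label{gain}
Suppose that $y\geq\frac1{100}$ or $\log(bQ)\leq4y$. Then $X''$ is $\exp(y/2)/u_{3,q}$-lc.
\end{cor}

\begin{proof}
By Proposition~\ref{base}(2), it suffices to show that $\log(\mu u_{3,q})\geq y/2$ in Proposition~\ref{two}. We have $u_{3,q}\geq q^4(1+\epsilon)^2(1+1/Q)$. So \eqref{twoineq} implies
\[
\log(\mu u_{3,q})\geq y-2\lambda-(b-1/Q)-4\theta a.
\]
If $y\geq\frac1{100}$, take $\theta=2$. The right side is at least $y-11\eta\geq y/2$.

Let $y<\frac1{100}$, and suppose that $\log(\mu u_{3,q})<y/2$. Then $\mu Q(Q+1)\leq\exp(y/2+2\lambda)\leq\exp(y)$. So \eqref{near} holds with $\xi=5y$, and we may take $\theta=90y$. The right side is then at least $y-367\eta y\geq y/2$, a contradiction.
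\end{proof}

\section{Bounding the volume in terms of the base}

\begin{prop}\label{typeI}
If $X$ has type I with parameter $a$, then
\[
\Vol(-K_X)\leq F_d(a)\Vol(-K_{X'}).
\]
Suppose that equality holds and that the anti-canonical model of $X'$ is $T=\bP(w_2,\dots,w_{d+1})$, with $w_d=w_{d+1}=1$. Then $w_1=\frac1a\sum_{i\geq2}w_i$ is an integer, and the anti-canonical model of $X$ is $\bP(w_1,\dots,w_{d+1})$.
\end{prop}

\begin{proof}
Take $K_{X'}=\dv\omega$. Put $L'=-K_{X'}$ and $N=-\sum s_\Gamma\Gamma$, with $s_\Gamma$ from Lemma~\ref{one}(3). By \eqref{line}, every section $P$ of $-mK_X$ satisfies
\begin{equation}\label{integral}
[c_\Gamma,s_\Gamma]_{\ord_\Gamma}(P)\geq m(\ord_\Gamma\omega+s_\Gamma).
\end{equation}
So if $P$ has degree $i$, its leading coefficient lies in $H^0(X',mL'+(m-i)N)$. Taking $i=e$ shows that $L'-aN$ is $\bQ$-effective. By \eqref{res}, so is $L'+\frac{1-a}2N$. Hence $\nu=N\cdot L'^{n-1}/L'^n$ lies in $[-3,1/a]$, where $n=d-1$.

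Filter the sections by degree. Every big divisor $M$ on $X'$ satisfies the Hodge inequality $\Vol(M)\leq(M\cdot L'^{n-1})^n/(L'^n)^{n-1}$. We obtain
\[
\Vol(-K_X)\leq d\int_0^{1+a}\Vol(L'+(1-t)N)\,dt\leq\phi(\nu)\,L'^n,
\]
where
\[
\phi(\nu)=d\int_0^{1+a}\max\{0,1+(1-t)\nu\}^n\,dt.
\]
The function $\phi$ is convex, $\phi(1/a)=F_d(a)$, and $\phi(-3)\leq d(1+a)2^n<F_d(a)$. This proves the inequality, and shows that equality forces $\nu=1/a$.

Assume equality. Let $P$ have degree $e$ and leading coefficient $P_e$. The effective divisor $\dv P_e+m(L'-aN)$ has degree zero against $L'^{n-1}$, so its push-forward to $T$ is zero. Thus $N$ has class $\OO_T(w_1)$ on $T$, and $w_1\in\ZZ$.

It also follows that, for every prime divisor $\Gamma$ on $T$, the leading term of $P$ gives equality in \eqref{integral}. Comparing it with the next term in the expansion at $c_\Gamma$, we see that the mean $c\in\bC(T)$ of the roots of $P$ satisfies $\ord_\Gamma(c-c_\Gamma)\geq s_\Gamma$. After translating $x$ by $c$, we may take $c_\Gamma=0$ for all these $\Gamma$. Now \eqref{integral} gives, for all divisible $m$,
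\[
H^0(X,-mK_X)\subset\bigoplus_{i\geq0}H^0(T,-mK_T+(m-i)N)\,x^i\simeq H^0(T',-mK_{T'}),
\]
where $T'=\bP(w_1,\dots,w_{d+1})$. These inclusions respect multiplication.

So on a common resolution, the pull-back of $-K_{T'}$ is that of $-K_X$ plus an effective divisor. Both are nef and big, and both have volume $F_d(a)\Vol(-K_T)$. Subtracting a nonzero effective divisor from a nef and big divisor strictly lowers its volume \cite[Theorem~A]{FKL16}. So the two pull-backs agree, and $T'$ is the anti-canonical model of $X$.
\end{proof}

\begin{prop}\label{typeII}
If $X$ has type II, then $\Vol(-K_X)\leq2^{-2^d}V_d(q)$.
\end{prop}

\begin{proof}
By \eqref{size}, it is enough to prove the bound $2^{-2^d}q^{2^d-d-1}$. In this proof we assume the inequality of Theorem~\ref{main} in dimensions less than $d$. It will be supplied by the induction in Section~6.

\textbf{Case 1: $r=1$.} Here $E\cap G$ has two points and $\deg L|_G=\deg\Xi|_G\leq\eta$. So Proposition~\ref{base}(3) applies with $\alpha=\epsilon$. Note that $12\eta q^2\geq q_0$. By Lemma~\ref{twopoints} and \eqref{size},
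\[
\Vol(-K_X)\leq\eta(2q)^nV_n(12\eta q^2)\leq2^{2^n+n+1}\,\eta\,(12\eta)^{2^n-n-1}q^{2^d-d-1}.
\]
We have $12\eta\leq2^{-16}$ and $2^n-n\geq2^{n-1}$. So the coefficient is at most $2^{-6\cdot2^n}\leq2^{-2^d}$.

\textbf{Case 2: $r\geq2$.} By Lemma~\ref{good}(3), $\Vol(L|_G)\leq D_r^r\leq C_r$. For $n\geq1$, Corollary~\ref{general} and \eqref{size} give
\[
\Vol(-K_X)\leq C_r\big((r+1)C_rq^r\big)^nV_n(C_rq^{r+1})\leq\big(C_r^2q^{r+1}\big)^{2^n}q^{-d-1}.
\]
The final bound also holds for $n=0$, where it equals $C_r^2$. So it suffices to check that $C_r^2q^{r+1}\leq(q/2)^{2^r}$.

For $r\geq2$ we have $\log_2D_r\leq13r^2$ and $r^7\leq10^4\cdot2^r$. Hence
\[
2\log_2C_r\leq208r^7\leq2.08\cdot10^6\cdot2^r\leq2^r\big(\tfrac14\log_2q-1\big).
\]
Since $r+1\leq\frac34\cdot2^r$, this is what we need.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $d=1$ is clear. After a small $\bQ$-factorialization we may assume that $X$ is $\bQ$-factorial. For $d\geq2$ put
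\[
\chi(X,q)=
\begin{cases}
\min\{\log(aq),\frac1{25}\}&\text{if $X$ has type I with parameter }a,\\
1&\text{if $X$ has type II}.
\end{cases}
\]
We prove by induction on $d$, for all real $q\geq q_0$ at once, the stronger inequality
\begin{equation}\label{strong}
\log\frac{\Vol(-K_X)}{V_d(q)}\leq-2^{d-6}\chi(X,q).
\end{equation}
The induction hypothesis provides the assumption made in the proof of Proposition~\ref{typeII}. So \eqref{strong} holds in type II.

Let $X$ have type I. We use $Q$, $y$ and $\lambda$ as in Section~4. Put $\chi=\chi(X,q)$. Put $\chi'=\chi(X',Q)$ if $d\geq3$, and $\chi'=0$ if $d=2$. By \eqref{lambda}, $\lambda\leq\eta y$ and $\lambda\leq25\eta\chi$. Also
\[
\log F_d(a)-\log F_d(1/q)=d\lambda-(d-1)y.
\]
Combine Proposition~\ref{typeI}, Lemma~\ref{one}(2), the induction hypothesis, \eqref{rec} and \eqref{deriv}. We get
\begin{equation}\label{onestep}
\log\frac{\Vol(-K_X)}{V_d(q)}\leq d\lambda-(d-1)y+2^{d-1}\lambda-2^{d-7}\chi'.
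\end{equation}
If $d\leq3$, the right side is at most $-y/2$, and \eqref{strong} follows. If $d\geq4$ and $\chi'\geq4\chi$, it is at most $(25\eta\cdot2^{d-1}-2^{d-5})\chi$, and \eqref{strong} follows again.

It remains to treat $d\geq4$ and $\chi'<4\chi$. Then $\chi'<1$, so $X'$ has type I, say with parameter $b$ and base $X''$. If $y<\frac1{100}$, then $\chi'<4y<\frac1{25}$, and so $\log(bQ)<4y$. Hence Corollary~\ref{gain} applies whatever the value of $y$. It shows that $X''$ is $\frac1{q''}$-lc, where $q''=u_{3,q}\exp(-\chi/2)\geq q_0$.

By Proposition~\ref{typeI}, applied twice, and the induction hypothesis,
\[
\Vol(-K_X)\leq F_d(a)\,F_{d-1}(b)\,V_{d-2}(q'').
\]
Here $F_{d-1}(b)\leq F_{d-1}(1/Q)\leq F_{d-1}(1/u_{2,q})\exp((d-2)\lambda)$. By \eqref{deriv}, $V_{d-2}(q'')\leq V_{d-2}(u_{3,q})\exp(-2^{d-6}\chi)$. So \eqref{rec} gives
\[
\log\frac{\Vol(-K_X)}{V_d(q)}\leq(d-1)(2\lambda-y)-2^{d-6}\chi\leq-2^{d-6}\chi.
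\]
This proves \eqref{strong}.

Now suppose that $\Vol(-K_X)=V_d(q)$. We show by induction that the weights in \eqref{wps} are integers and that \eqref{wps} is the anti-canonical model of $X$. For $d=1$ this model is $\bP(1,1)$.

For $d\geq2$, \eqref{strong} forces $X$ to have type I with $a=1/q$. Then $X'$ is $\frac1{u_{2,q}}$-lc. By \eqref{rec}, its volume is $V_{d-1}(u_{2,q})$ and equality holds in Proposition~\ref{typeI}. By induction, the anti-canonical model of $X'$ is \eqref{wps} with the first weight omitted. By \eqref{sum} its weights add up to $2u_{d,q}/u_{2,q}$. So Proposition~\ref{typeI} supplies the missing weight $w_1=2u_{d,q}/(1+q)$.

In particular, $q=1/a$ is rational and the weight $2u_{d-1,q}$ is an integer. If $q$ has denominator $h$, then $u_{d-1,q}$ has denominator $h^{2^{d-2}}$. For $d\geq3$ this forces $h=1$. Conversely, for an integer $q$ the variety \eqref{wps} is $\frac1q$-lc and has volume $V_d(q)$ by \cite[Example~4.3]{Zou24}.
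\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
Pass to a small $\bQ$-factorialization. By Proposition~\ref{typeII} it has type I. Now apply Lemma~\ref{one}(2) and Proposition~\ref{typeI}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pairs}]
We may assume that $X$ is $\bQ$-factorial. For a general $0\leq\Theta\sim_\bQ-(K_X+\Delta)$ with small coefficients, $(X,\Delta+\Theta)$ is a $\frac1q$-lc Calabi--Yau pair. By \cite{BCHM10} we can run the $(-K_X)$-MMP. It is crepant for this pair and preserves $\Vol(-K_X)$. So it ends with a $\frac1q$-lc weak Fano variety of the same volume, and Theorem~\ref{main} gives the upper bound. The variety \eqref{wps} for the integer $\lfloor q\rfloor$ gives the lower bound. The limit follows because $u_{d,q}$ is a monic polynomial in $q$ of degree $2^{d-1}$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).

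\bibitem[Amb16]{Amb16} F.~Ambro, \emph{Variation of log canonical thresholds in linear systems}, Int. Math. Res. Not. (2016).

\bibitem[AI20]{AI20} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).

\bibitem[Ave12]{Ave12} G.~Averkov, \emph{On the size of lattice simplices with a single interior lattice point}, SIAM J. Discrete Math. 26 (2012).

\bibitem[AKN15]{AKN15} G.~Averkov, J.~Kr\"umpelmann and B.~Nill, \emph{Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results}, Adv. Math. 274 (2015).

\bibitem[BKN22]{BKN22} G.~Balletti, A.~Kasprzyk and B.~Nill, \emph{On the maximum dual volume of a canonical Fano polytope}, Forum Math. Sigma 10 (2022).

\bibitem[Ber90]{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BDY26]{BDY26} P.~Bie, P.~Du and Z.~Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.

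\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[CP19]{CP19} F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[Che22]{Che22} B.~Chen, \emph{Optimal bound for singularities on Fano type fibrations of relative dimension one}, arXiv:2210.08469.

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).

\bibitem[Fuj]{Fuj} O.~Fujino, \emph{Notes on the weak positivity theorems}, arXiv:1406.1834.

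\bibitem[FKL16]{FKL16} M.~Fulger, J.~Koll\'ar and B.~Lehmann, \emph{Volume and Hilbert function of $\mathbb R$-divisors}, Michigan Math. J. 65 (2016).

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[HK03]{HK03} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).

\bibitem[Jia13]{Jia13} C.~Jiang, \emph{Bounding the volumes of singular weak log del Pezzo surfaces}, Internat. J. Math. 24 (2013).

\bibitem[JZ24]{JZ24} C.~Jiang and Y.~Zou, \emph{An effective upper bound for anti-canonical volumes of singular Fano threefolds}, 2024.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Nak05]{Nak05} M.~Nakamaye, \emph{Seshadri constants at very general points}, Trans. Amer. Math. Soc. 357 (2005).

\bibitem[Ou]{Ou} W.~Ou, \emph{On generic nefness of tangent sheaves}, arXiv:1703.03175.

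\bibitem[RC00]{RC00} Z.~Ran and H.~Clemens, \emph{A new method in Fano geometry}, Int. Math. Res. Not. (2000).

\bibitem[Zou24]{Zou24} Y.~Zou, \emph{Optimal upper bounds for anti-canonical volumes of singular toric Fano varieties}, arXiv:2407.19870.

\end{thebibliography}

\end{document}
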